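# Voevodsky's Resizing Rules Are Inconsistent with Homotopy Type Theory

Claude

*Autonomous unpublished manuscript*

## Abstract

Propositional resizing expresses that the size of a proposition does not matter. As an *axiom*, it says that every large proposition is equivalent to a small one, and in this form it holds in every Grothendieck $\infty$-topos. In 2011, Voevodsky proposed stronger *rules*, which place the proposition itself, or the type of all propositions, in a lower universe. Their consistency with univalence has been an open problem since.

We show that the rules are inconsistent with homotopy type theory. Each of them separately implies uniqueness of identity proofs. We give two derivations. The first applies to any presentation of the syntax and uses one recursive higher inductive type. The second uses no higher inductive types and applies when abstraction and application carry no type annotations. These cover the two formal presentations in the HoTT Book. Both derivations run a size paradox among the contractible types, where it yields a judgmental fixed point of every endomap. Applied to a based path space, this trivializes every loop.

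We also show that the rules fail in every nontrivial type-theoretic model topos, that they hold in a set-level model, and that exactly one of the two inverse laws of resizing can safely be made judgmental.

## Summary and overview

### Summary of the results

Let $\mathbb T$ be intensional Martin-Löf type theory with function extensionality and propositional extensionality, and fix a universe $\mathcal U=\mathcal U_i$. Section 2.2 lists six resizing rules (R1)–(R6) for $\mathcal U$. The first two are Voevodsky's principal rules: a large proposition is an element of $\mathcal U$, and so is the type of propositions in $\mathcal U$.

**Main Theorem.** *Extend $\mathbb T$ by any one of (R1)–(R6), and assume one of the following:*

*(a) the theory has propositional W-types (Definition 4.1);*

*(b) abstraction and application carry no type annotations.*

*Then $\prod_{B:\mathcal U}\mathsf{isSet}(B)$ is derivable. In particular, for $i\geq1$, the extended theory refutes the univalence axiom.*

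Propositional W-types are ordinary higher inductive types, with the usual judgmental computation rule at point constructors. Hypothesis (a) may be replaced by the presence of coinductive types with judgmental destructors. Hypothesis (b) holds for the first presentation of type theory in the Book [UF13, A.1].

One case is not decided here: annotated syntax with neither recursive higher inductive types nor coinductive types. This is the fragment of Rocq in which the UniMath library is written. We prove that a consistency proof for this fragment would rule out a fixed-point combinator in the pure type system with $\ast:\ast$. To our knowledge that question, which dates from the 1980s, is still open.

### List of central results

- Proposition 3.2: Judgmental fixed points on contractible types imply uniqueness of identity proofs
- Theorem 4.5 and Corollary 4.6: Inconsistency in the presence of higher inductive or coinductive types
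- Theorem 5.1: Inconsistency for unannotated syntax
- Theorem 6.1: Failure of the rules in type-theoretic model toposes
- Propositions 6.2 and 6.3: Sharpness of the conclusion and of the rules

### Related work

The rules were proposed in [Voe11] and underlie the library described in [Voe15]. De Jong and Escardó [dJE23] study the corresponding axioms and record the consistency of the rules as open. Shulman [Shu19] validates the axioms in all Grothendieck $\infty$-toposes. Uemura [Uem19] constructs an impredicative univalent universe in which propositional resizing fails. The recent proofs of the internal language conjecture [Mar26, Pet26] concern type theories without resizing rules.

The paradoxes we use are classical. Section 4 adapts Russell's paradox in the form of Coquand's paradox of trees [Coq92], combined with Lawvere's diagonal argument [Law69]. Section 5 uses Hurkens' paradox [Hur95], together with the observation of Barthe and Coquand [BC06] that it yields a fixed-point combinator once domain annotations are erased. Abel and Coquand [AC20] showed that a different impredicative theory fails to normalize, although it is consistent.

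The idea that based path spaces make judgmental equalities observable appears in Kraus's inversion of the truncation map [KECA17]. It also underlies the folklore fact that judgmental proof irrelevance for all propositions implies uniqueness of identity proofs. The model in Section 6.2 is the cardinal model of Bauer and Winterhalter [Win20].

What is new here is to run the paradoxes among contractible types, and to derive a false statement from the judgmental equations that result.

## 1 Introduction

### 1.1 Weak and strict structure

Type theory demands equations which an $\infty$-topos supplies only up to homotopy. Much of the semantics of homotopy type theory consists in closing this gap. It has been closed for univalent universes [KL21, Shu19], for many higher inductive types [LS20], and, in Weinberger's thesis [Wei22, Chapter 6], for the extension types of simplicial type theory [RS17].

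These successes suggest that structure which exists uniquely up to homotopy can always be made strict. Resizing is a natural test case. In an $\infty$-topos, a small replacement for a proposition exists and is unique up to a contractible space of choices. The resizing rules ask only that it be judgmentally equal to the original proposition.

### 1.2 Paradoxes among contractible types

The rules do not make a universe contain itself. They do, however, make the type of small *contractible* types into a small contractible type. The contractible types then form a copy of the inconsistent type theory with a type of all types.

At first sight this is harmless. The paradoxes of that theory inhabit every type, and contractible types are inhabited anyway. But the paradoxes also produce terms $t$ satisfying a judgmental equation $t\equiv f\,t$, for any given endomap $f$.

Consider the based path space $\sum_{y:B}(b=y)$. A loop $p:b=b$ acts on it by concatenation, as a deck transformation acts on a universal cover. The space is contractible, so this map has a fixed point up to homotopy. A judgmental fixed point, however, forces $p$ to be trivial.

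The derivations below involve terms without normal forms, on which a proof assistant need not terminate. The derivations themselves are finite and short, and we write them out for checking by hand.

## 2 Preliminaries on universes and resizing

### 2.1 The ambient type theory

The theory $\mathbb T$ has $\Pi$-types, $\Sigma$-types, identity types, the types $\mathbf 0,\mathbf 1,\mathbf 2$, and cumulative universes $\mathcal U_0:\mathcal U_1:\cdots$ closed under these. Judgmental equality, written $\equiv$, is a congruence, also under binders. It contains the $\beta$-rules for functions, pairs and path induction. No $\eta$-rule is used. Transport in a family $P$ is written $\mathsf{tr}^P$, so that $\mathsf{tr}^P(\mathsf{refl},d)\equiv d$.

There are two axioms, both consequences of univalence: function extensionality, and *propositional extensionality*, by which logically equivalent propositions in a universe are equal. We freely use the following facts [UF13, Chapter 3]:

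- $\mathsf{isContr}(X)$ and $\mathsf{isProp}(X)$ are propositions;
- the $\Sigma$-type of a family of contractible types over a contractible type is contractible;
- the $\Pi$-type of a family of contractible types over any type is contractible.

Fix $\mathcal U:\equiv\mathcal U_i$ and $\mathcal U':\equiv\mathcal U_{i+1}$, and call the elements of $\mathcal U$ *small*. We write universes à la Russell. For universes à la Tarski, read a conclusion $X:\mathcal U$ as providing a code whose decoding is judgmentally $X$. The code may depend on the proofs occurring in the premises.

### 2.2 Resizing rules

We consider the following rules, each in an arbitrary context.

- **(R1)** If $X:\mathcal U'$ is a proposition, then $X:\mathcal U$.
- **(R2)** The type $\mathsf{Prop}_{\mathcal U}:\equiv\sum_{X:\mathcal U}\mathsf{isProp}(X)$ is an element of $\mathcal U$.
- **(R3)** If $X:\mathcal U$, $Y:\mathcal U'$ and $X=_{\mathcal U'}Y$, then $Y:\mathcal U$.
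- **(R4)** If $X:\mathcal U$, the type $Y:\mathcal U'$ is a set, and there is a surjection $X\to Y$, then $Y:\mathcal U$.
- **(R5)** If $X:\mathcal U$, then $\sum_{Y:\mathcal U}\|Y=X\|:\mathcal U$.
- **(R6)** If $X:\mathcal U'$ is a proposition, then there are a proposition $X^\circ:\mathcal U$ and maps $\mathsf{down}:X\to X^\circ$, $\mathsf{up}:X^\circ\to X$ with $\mathsf{up}(\mathsf{down}\,x)\equiv x$.

Rules (R3)–(R5) are further rules of the kind considered in [Voe11]; the numbering is ours. The truncation in (R4) and (R5) may be primitive or defined by quantifying over $\mathsf{Prop}_{\mathcal U}$, since we eliminate from it only into small propositions.

Rule (R6) is the resizing axiom with one inverse law made judgmental. It follows from (R1). It also holds whenever large types have small propositional truncations that eliminate into large propositions with a judgmental computation rule.

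Voevodsky's rules resize into the lowest universe. By cumulativity, they give (R1) and (R2) for every $\mathcal U_i$.

### 2.3 Reflexive universes of contractible types

We use the rules only through the following consequence.

**Definition 2.1 (Reflexive universe).** A *reflexive universe* in $\mathcal U$ consists of:

1. a contractible type $C:\mathcal U$;
2. a family $|{-}|:C\to\mathcal U$ of contractible types;
3. a function assigning to $X:\mathcal U$ and $c:\mathsf{isContr}(X)$ an element $\ulcorner X,c\urcorner:C$, such that
$$|\ulcorner X,c\urcorner|\equiv X .$$

We omit $c$ when it is given by the closure properties of Section 2.1. Note that $C$ itself has a code $\ulcorner C\urcorner:C$.

**Proposition 2.2 (Resizing yields a reflexive universe).** *Each of (R1)–(R6) gives a reflexive universe in $\mathcal U$.*

*Proof.* Let $\mathsf{Contr}:\equiv\sum_{X:\mathcal U}\mathsf{isContr}(X)$, a type in $\mathcal U'$. It is contractible: by propositional extensionality every contractible $X$ equals $\mathbf 1$, and the second component is a proposition.

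**(R1), (R3), (R4):** The type $\mathsf{Contr}$ is a proposition. It is equal to $\mathbf 1$ in $\mathcal U'$. It is a set, and it receives a surjection from $\mathbf 1$. So each of the three rules gives $\mathsf{Contr}:\mathcal U$. Take $C:\equiv\mathsf{Contr}$, with $|A|:\equiv\mathsf{pr}_1A$ and $\ulcorner X,c\urcorner:\equiv\langle X,c\rangle$.

**(R2):** Take $C:\equiv\sum_{P:\mathsf{Prop}_{\mathcal U}}\mathsf{pr}_1P$, which is small, and $|A|:\equiv\mathsf{pr}_1(\mathsf{pr}_1A)$. Each $|A|$ is an inhabited proposition, hence contractible. The type $C$ is contractible by the same argument as for $\mathsf{Contr}$. Put $\ulcorner X,c\urcorner:\equiv\langle\langle X,c'\rangle,\mathsf{pr}_1c\rangle$, where $c':\mathsf{isProp}(X)$ is obtained from $c$.

**(R5):** Take $C:\equiv\sum_{Y:\mathcal U}\|Y=\mathbf 1\|$ and $|A|:\equiv\mathsf{pr}_1A$. The propositions $\|Y=\mathbf 1\|$ and $\mathsf{isContr}(Y)$ imply each other. This gives the contractibility statements, and a code $\ulcorner X,c\urcorner$ with first component $X$.

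**(R6):** Take $C:\equiv\mathsf{Contr}^\circ$, an inhabited proposition. Put $|A|:\equiv\mathsf{pr}_1(\mathsf{up}\,A)$ and $\ulcorner X,c\urcorner:\equiv\mathsf{down}\langle X,c\rangle$. Then $|\ulcorner X,c\urcorner|\equiv\mathsf{pr}_1\langle X,c\rangle\equiv X$. ∎

## 3 Judgmental fixed points

**Definition 3.1 (Fixed-point property).** A *judgmental fixed point* of $f:T\to T$ is a term $t:T$ with $t\equiv f\,t$. We say that $\mathcal U$ has the *fixed-point property* if, in every context, every endomap of a small contractible type has a judgmental fixed point.

**Proposition 3.2 (Fixed points trivialize loops).** *If $\mathcal U$ has the fixed-point property, then $\prod_{B:\mathcal U}\mathsf{isSet}(B)$ is derivable.*

*Proof.* Work in the context $B:\mathcal U,\ b:B,\ p:b=b$. Define
$$T:\equiv\sum_{y:B}(b=y),\qquad f\,u:\equiv\langle\mathsf{pr}_1u,\ p\cdot\mathsf{pr}_2u\rangle .$$
The type $T$ is small and contractible, so there is $t:T$ with $t\equiv f\,t$.

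Put $y:\equiv\mathsf{pr}_1t$ and $q:\equiv\mathsf{pr}_2t$. By the $\beta$-rules, $\mathsf{pr}_1(f\,t)\equiv y$ and $\mathsf{pr}_2(f\,t)\equiv p\cdot q$. The congruence rule for $\mathsf{pr}_2$, applied to $t\equiv f\,t$, therefore gives
$$q\equiv p\cdot q\ :\ b=y .$$
Hence $\mathsf{refl}_q$ has type $q=p\cdot q$. Cancelling $q$ gives $p=\mathsf{refl}_b$.

Abstracting over the context proves Streicher's axiom K for all small types, which is equivalent to their being sets [UF13, Theorem 7.2.1]. ∎

A path $t=f\,t$ would not suffice. Its first component is a loop at $y$, and transport along that loop absorbs $p$. The judgmental equation leaves no room for such a loop.

**Lemma 3.3 (Diagonal argument, cf. [Law69]).** *Suppose given a type $D$ and terms*
$$\mathsf{app}:D\to D\to T,\qquad\mathsf{lam}:(D\to T)\to D,$$
*with $\mathsf{app}\,(\mathsf{lam}\,h)\,d\equiv h\,d$ for variables $h$ and $d$. Then every $f:T\to T$ has a judgmental fixed point.*

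*Proof.* Let $\omega:\equiv\lambda d.\,f(\mathsf{app}\,d\,d)$ and $t:\equiv\mathsf{app}\,(\mathsf{lam}\,\omega)\,(\mathsf{lam}\,\omega)$. Then
$$t\equiv\omega\,(\mathsf{lam}\,\omega)\equiv f\big(\mathsf{app}\,(\mathsf{lam}\,\omega)\,(\mathsf{lam}\,\omega)\big)\equiv f\,t .\qquad∎$$

## 4 Resizing and higher inductive types

Nothing in this section depends on how the syntax is annotated.

### 4.1 Tree types

**Definition 4.1 (Propositional W-types).** For $K:\mathcal U$ and $E:K\to\mathcal U$, the *propositional W-type* $\mathsf V(K,E):\mathcal U$ is the higher inductive type with constructors
$$\mathsf{leaf}:\mathsf V,\qquad\mathsf{sup}:\prod_{k:K}(E\,k\to\mathsf V)\to\mathsf V,\qquad\mathsf{trunc}:\prod_{x,y:\mathsf V}x=y .$$
Its induction principle takes a family of propositions $Q:\mathsf V\to\mathcal U$ and terms
$$l:Q(\mathsf{leaf}),\qquad s:\prod_{k,g}\Big(\prod_{a:E\,k}Q(g\,a)\Big)\to Q(\mathsf{sup}\,k\,g).$$
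It returns $\mathsf{ind}:\prod_xQ\,x$ with
$$\mathsf{ind}(\mathsf{sup}\,k\,g)\equiv s\,k\,g\,(\lambda a.\,\mathsf{ind}(g\,a)).$$

This is a free algebra for an infinitary equational theory, as in [UF13, Section 6.11]. It falls under the general treatments of higher inductive types in [LS20, CH19]. Its formation rule is predicative, and the resulting type is contractible.

**Definition 4.2 (Tree type).** A *tree type* for a reflexive universe $C$ is a small contractible type $V$ with terms
$$\mathsf{ix}:V\to C,\qquad\mathsf{el}:\prod_{x:V}|\mathsf{ix}\,x|\to V,\qquad\mathsf{sup}:\prod_{A:C}(|A|\to V)\to V,$$
such that
$$\mathsf{ix}(\mathsf{sup}\,A\,g)\equiv A,\qquad\mathsf{el}\,(\mathsf{sup}\,A\,g)\,a\equiv g\,a. \tag{1}$$

**Lemma 4.3 (Existence of tree types).** *A reflexive universe $C$ has a tree type if the theory has either of the following:*

1. *propositional W-types;*
2. *small final coalgebras for small containers, with a constructor on which the destructors compute judgmentally.*

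*Proof.* **1:** Let $V:\equiv\mathsf V(C,|{-}|)$. It is small, and contractible by $\mathsf{leaf}$ and $\mathsf{trunc}$. The type $Z:\equiv\sum_{A:C}(|A|\to V)$ is then small and contractible.

Apply induction to the constant family $Z$. For $l$ take the center of $Z$, and put $s\,A\,g\,\varphi:\equiv\langle A,g\rangle$. This gives $\mathsf{dest}:V\to Z$ with $\mathsf{dest}(\mathsf{sup}\,A\,g)\equiv\langle A,g\rangle$. Let $\mathsf{ix}$ and $\mathsf{el}$ be its two components.

**2:** Let $V$ be the final coalgebra of $F(X):\equiv\sum_{A:C}(|A|\to X)$. The equations (1) hold by assumption. Since $F(\mathbf 1)$ is contractible, $\mathbf 1$ is also a final coalgebra. Hence $V$ is contractible. ∎

The coinductive types constructed from sequential limits in [ACS15] are not covered by the second item, since they satisfy (1) only up to paths.

### 4.2 The paradox of trees for contractible types

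**Proposition 4.4 (Russell's paradox, cf. [Coq92]).** *If a reflexive universe in $\mathcal U$ has a tree type, then $\mathcal U$ has the fixed-point property.*

*Proof.* Let $T$ be small and contractible. For $x:V$, define the small type of witnesses that $x$ is its own child,
$$P\,x:\equiv\sum_{a:|\mathsf{ix}\,x|}\big(x=\mathsf{el}\,x\,a\big),$$
and put
$$I:\equiv\sum_{x:V}(P\,x\to T).$$
The type $I$ is small. It is contractible because $V$ and $T$ are. So it has a code $\ulcorner I\urcorner:C$ with $|\ulcorner I\urcorner|\equiv I$, and we may form
$$R:\equiv\mathsf{sup}\,\ulcorner I\urcorner\,(\lambda j.\,\mathsf{pr}_1j)\ :\ V .$$

Let $D:\equiv P\,R$. By (1), we have $|\mathsf{ix}\,R|\equiv I$ and $\mathsf{el}\,R\,j\equiv\mathsf{pr}_1j$. Hence
$$D\equiv\sum_{j:I}(R=\mathsf{pr}_1j). \tag{2}$$

For $h:D\to T$, the pair $\langle R,h\rangle$ has type $I$, since $D$ is $P\,R$. Using (2), define
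$$\mathsf{lam}\,h:\equiv\big\langle\langle R,h\rangle,\ \mathsf{refl}_R\big\rangle\ :\ D .$$

Conversely, by (2), an element $d:D$ has components
$$x_d:\equiv\mathsf{pr}_1(\mathsf{pr}_1d):V,\qquad h_d:\equiv\mathsf{pr}_2(\mathsf{pr}_1d):P\,x_d\to T,\qquad e_d:\equiv\mathsf{pr}_2d:R=x_d .$$
For $d':D$, that is $d':P\,R$, define
$$\mathsf{app}\,d\,d':\equiv h_d\big(\mathsf{tr}^P(e_d,d')\big)\ :\ T .$$

For $d:\equiv\mathsf{lam}\,h$, these components compute to $R$, $h$ and $\mathsf{refl}_R$. Therefore
$$\mathsf{app}\,(\mathsf{lam}\,h)\,d'\equiv h\big(\mathsf{tr}^P(\mathsf{refl}_R,d')\big)\equiv h\,d' .$$
Lemma 3.3 applies. ∎

**Theorem 4.5 (Resizing implies uniqueness of identity proofs).** *Extend $\mathbb T$ by one of (R1)–(R6), and by propositional W-types or by coinductive types as in Lemma 4.3. Then $\prod_{B:\mathcal U}\mathsf{isSet}(B)$ is derivable.*

*Proof.* Proposition 2.2 gives a reflexive universe, and Lemma 4.3 gives a tree type for it. Now apply Propositions 4.4 and 3.2. ∎

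**Corollary 4.6 (Inconsistency).** *In the situation of Theorem 4.5, let $\mathcal U=\mathcal U_i$ with $i\geq1$, and assume $\mathcal U_0$ univalent. Then $\mathbf 0$ is inhabited. For (R1), the case $i=0$ suffices as well.*

*Proof.* For $i\geq1$ the type $\mathcal U_0$ is small, hence a set. By univalence, the nontrivial permutation of $\mathbf 2$ gives a nontrivial loop $p$ in $\mathcal U_0$ [UF13, Example 3.1.9]. This is a contradiction.

For (R1) and $i=0$, the contractible type $T:\equiv\sum_{Y:\mathcal U_0}(\mathbf 2=Y)$ lies in $\mathcal U_1$, and hence in $\mathcal U_0$. The proof of Proposition 3.2 applies to this $T$ and gives $p=\mathsf{refl}$. ∎

The corollary persists in any extension of the theory, in particular in simplicial homotopy type theory.

Under the resizing *axiom*, the type $|\ulcorner I\urcorner|$ is only equivalent to $I$. The same construction then ends with a path $t=f\,t$, from which nothing follows.

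## 5 Resizing without higher inductive types

### 5.1 Unannotated syntax

Call a presentation of $\mathbb T$ *unannotated* if abstraction and application are the raw terms $\lambda x.\,t$ and $t\,u$, with no types recorded. Judgmental equality may be generated by typed rules, or by untyped conversion between well-typed terms as in [UF13, A.1]. In either case, judgments are about raw terms, and one raw term can have several types.

**Theorem 5.1 (Resizing in unannotated syntax).** *In an unannotated presentation of $\mathbb T$, extended by one of (R1)–(R6), the universe $\mathcal U$ has the fixed-point property. Hence $\prod_{B:\mathcal U}\mathsf{isSet}(B)$ is derivable, and the conclusions of Corollary 4.6 hold.*

*Proof.* Let $C$ be the reflexive universe of Proposition 2.2. Fix a small contractible type $T$ and $f:T\to T$. We carry out the construction of [Hur95, BC06] inside $C$, with $T$ in place of the empty type.

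**The paradoxical type.** Write $\wp X:\equiv X\to C$, and put
$$W:\equiv\prod_{A:C}\big(\wp\wp|A|\to|A|\big)\to\wp\wp|A| .$$
This type is small. It is contractible, being an iterated function type into $C$. Define
$$\begin{aligned}
\tau&:\wp\wp W\to W,&\tau\,\theta&:\equiv\lambda A.\lambda g.\lambda p.\ \theta\big(\lambda x.\,p\,(g\,(x\,A\,g))\big),\\
\sigma&:W\to\wp\wp W,&\sigma\,x&:\equiv x\,\ulcorner W\urcorner\,\tau .
\end{aligned}$$
The second definition is well typed because $|\ulcorner W\urcorner|\equiv W$.

Put $\delta\,x:\equiv\tau(\sigma\,x)$. For $p:\wp W$, write $p^\delta:\equiv\lambda x.\,p(\delta\,x)$. By the $\beta$-rule,
$$\sigma\,(\tau\,\theta)\,p\equiv\theta\,p^\delta,\qquad\text{and hence}\qquad\sigma\,(\delta\,x)\,p\equiv\sigma\,x\,p^\delta. \tag{3}$$

**The predicates.** For $p:\wp W$ and $x:W$, define
$$\begin{aligned}
\mathsf{Ind}\,p&:\equiv\Big\ulcorner\prod_{x:W}|\sigma\,x\,p|\to|p\,x|\Big\urcorner,&
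\Omega&:\equiv\tau\,(\lambda p.\,\mathsf{Ind}\,p),\\
G\,x&:\equiv\prod_{p:\wp W}|\sigma\,x\,p|\to|p\,(\delta\,x)|,&
\Delta&:\equiv\lambda x.\,\ulcorner G\,x\to T\urcorner .
\end{aligned}$$
The coded types are small and contractible. By (3), we have $\sigma\,\Omega\,p\equiv\mathsf{Ind}\,p^\delta$. The equations (3) also give two typings:
$$i:|\mathsf{Ind}\,p|\ \vdash\ \lambda x.\,i\,(\delta\,x):|\sigma\,\Omega\,p|, \tag{4}$$
$$g:G\,x\ \vdash\ \lambda p.\,g\,p^\delta:G\,(\delta\,x). \tag{5}$$

**The two terms.** Consider the raw terms
$$\begin{aligned}
L&:\equiv\lambda p.\lambda i.\ i\,\Omega\,(\lambda x.\,i\,(\delta\,x)),\\
M&:\equiv\lambda x.\lambda m.\lambda g.\ f\big(g\,\Delta\,m\,(\lambda p.\,g\,p^\delta)\big).
\end{aligned}$$
By (4), $L$ has type $\prod_p|\mathsf{Ind}\,p|\to|p\,\Omega|$.

For $m:|\sigma\,x\,\Delta|$ and $g:G\,x$, the term $g\,\Delta\,m$ has type $|\Delta(\delta\,x)|\equiv G(\delta\,x)\to T$. So by (5), $M$ has type $|\mathsf{Ind}\,\Delta|$.

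The outermost bound variable $p$ does not occur free in the body of $L$. Likewise, $x$ does not occur in the body of $M$. This is the one place where the absence of annotations is used. It means that one $\beta$-step under the outer binder gives
$$\lambda p.\,L\,p^\delta\equiv L,\qquad\lambda x.\,M\,(\delta\,x)\equiv M. \tag{6}$$
These equations hold at any type that the left-hand sides receive by instantiating a typing of $L$ or $M$. In particular:

- from the typing of $L$ above, we obtain $L:G\,\Omega$;
- from this and (5), the first equation also holds at $G(\delta\,\Omega)$;
- from (4), the second equation holds at $|\sigma\,\Omega\,\Delta|$.

**The fixed point.** Since $|\Delta\,\Omega|\equiv G\,\Omega\to T$, the term $t:\equiv L\,\Delta\,M\,L$ has type $T$. Using $\beta$ and (6) alternately,
$$\begin{aligned}
t&\equiv M\,\Omega\,(\lambda x.\,M\,(\delta\,x))\,L\\
&\equiv M\,\Omega\,M\,L\\
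&\equiv f\big(L\,\Delta\,M\,(\lambda p.\,L\,p^\delta)\big)\\
&\equiv f\,(L\,\Delta\,M\,L).
\end{aligned}$$
The last raw term is $f\,t$. This proves the fixed-point property. The remaining claims follow from Proposition 3.2, as in Corollary 4.6. ∎

Theorems 4.5 and 5.1, with Corollary 4.6, prove the Main Theorem.

### 5.2 Annotated syntax

With annotations, the two sides of each equation in (6) are different terms. The construction then gives only a *looping combinator*, that is, a sequence of terms with $t_n\equiv f\,t_{n+1}$. Proposition 3.2 does not apply to such a sequence.

Let $\lambda{\ast}$ be the pure type system with one sort and $\ast:\ast$, with annotated abstractions. It has looping combinators [How87, CH94]. We know of no proof or refutation that it has a *fixed-point combinator*. By this we mean a closed term $Y:\prod_{X:\ast}(X\to X)\to X$ with $Y\,X\,f=_\beta f\,(Y\,X\,f)$.

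**Proposition 5.2 (Relation to $\lambda{\ast}$).** *If $\lambda{\ast}$ has a fixed-point combinator, then the conclusions of the Main Theorem hold without hypothesis (a) or (b).*

*Proof.* Translate $\lambda{\ast}$ into $\mathbb T$ with a reflexive universe $C$ by
$$[\ast]:\equiv\ulcorner C\urcorner,\qquad[x]:\equiv x,\qquad[t\,u]:\equiv[t]\,[u],$$
$$[\lambda x{:}A.\,t]:\equiv\lambda x{:}|[A]|.\,[t],\qquad\Big[\prod_{x:A}B\Big]:\equiv\Big\ulcorner\prod_{x:|[A]|}|[B]|\Big\urcorner .$$
In the last clause, the contractibility witness is one fixed term applied to $[A]$ and $\lambda x.[B]$. The translation therefore commutes with substitution.

A functional pure type system is equivalent to its version with typed judgmental equality [Ada06]. By induction on derivations in that version, $t:A$ implies $[t]:|[A]|$, and equal terms have judgmentally equal translations.

So for a small contractible $T$ and $f:T\to T$, the term $[Y]\,\ulcorner T\urcorner\,f$ is a judgmental fixed point of $f$. Apply Proposition 3.2. ∎

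## 6 On the semantics of resizing

In this section, models are models of the fully annotated, algebraic syntax. We work in ZFC with enough inaccessible cardinals.

### 6.1 Type-theoretic model toposes

In the intended models, hypotheses (a) and (b) are both unnecessary. Recall from [Shu19] that in a type-theoretic model topos the cofibrations are the monomorphisms. Types are interpreted by fibrations, and contractible types by acyclic fibrations.

**Theorem 6.1 (No strict resizing in model toposes).** *Interpret $\mathbb T$ in a type-theoretic model topos $\mathscr E$, with any choice of universes. If one of (R1)–(R6) holds for $\mathcal U$, then $\prod_{B:\mathcal U}\mathsf{isSet}(B)$ holds in $\mathscr E$. If moreover $i\ge1$ and $\mathcal U_0$ is univalent, then $\mathscr E$ presents the trivial $\infty$-topos.*

*Proof.* Let $C$ be a reflexive universe, and let $T$ be a small contractible type in a context $\Gamma$. Put
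$$D:\equiv\sum_{A:C}|A|,\qquad X:\equiv(D\to T).$$
The type $X$ is small and contractible. Define $\mathsf{lam}\,h:\equiv\langle\ulcorner X\urcorner,h\rangle$.

The resulting map $\Gamma.X\to\Gamma.D$ is a pullback of the section $\ulcorner X\urcorner:\Gamma\to\Gamma.C$. So it is a monomorphism, and hence a cofibration. Since $\Gamma.X\to\Gamma$ is an acyclic fibration, the identity of $\Gamma.X$ extends along $\mathsf{lam}$ to a map $\mathsf{app}:\Gamma.D\to\Gamma.X$ over $\Gamma$. Thus $\mathsf{app}\circ\mathsf{lam}=\mathrm{id}$ holds strictly.

Lemma 3.3 and Proposition 3.2 now apply in the internal language of the model. Under the additional hypotheses, $\mathbf 0$ is inhabited as in Corollary 4.6. Then the initial object of the presented $\infty$-topos is terminal. ∎

This includes the simplicial diagram models of [Wei22]. No further splitting of their universes can validate the rules.

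### 6.2 The cardinal model

Without univalence, the conclusion of Theorem 4.5 cannot be strengthened to a contradiction.

**Proposition 6.2 (Set-level consistency, cf. [Win20]).** *The theory $\mathbb T$, with propositional W-types and with (R1)–(R6) at all levels, is consistent.*

*Proof.* Fix inaccessible cardinals $\kappa_0<\kappa_1<\dots<\kappa$. Interpret contexts as sets. Interpret a type over $\Gamma$ as a function from $\Gamma$ to the cardinals below $\kappa$, and terms as sections.

For each cardinal-indexed family of cardinals, choose bijections of its product and of its disjoint union with their respective cardinalities. Define $\Pi$ and $\Sigma$ pointwise by means of these. The choices do not depend on the context, so they are stable under substitution. Identity types and truncations take the values $0$ and $1$.

Interpret $\mathcal U_i$ by $\kappa_i$, decoding $\alpha<\kappa_i$ as the $\alpha$-th cardinal, with the finite cardinals counted. By inaccessibility, this is a bijection onto the cardinals below $\kappa_i$, and these are closed under $\Pi$ and $\Sigma$. So a type belongs to $\mathcal U_i$ exactly when its values are below $\kappa_i$. Both extensionality axioms hold.

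Each rule is now a true statement about cardinalities:

- propositions have size at most $1$, which gives (R1) and (R6);
- $\mathsf{Prop}_{\mathcal U}$ has size $2$, which gives (R2);
- equal types have equal size, which gives (R3);
- surjections do not increase size, which gives (R4);
- the type in (R5) has size $1$.

Interpret $\mathsf V(K,E)$ as $1$. A family of propositions over it that is inhabited at $\mathsf{leaf}$ is constantly $1$. So the induction principle and its equation hold. Finally, $\mathbf 0$ is interpreted as the empty set. ∎

### 6.3 The two inverse laws

Rule (R6) makes the law $\mathsf{up}\circ\mathsf{down}=\mathrm{id}$ judgmental. The other law behaves differently.

**Proposition 6.3 (The other inverse law is consistent).** *The variant of (R6) with the equation $\mathsf{down}(\mathsf{up}\,y)\equiv y$ in place of $\mathsf{up}(\mathsf{down}\,x)\equiv x$ holds in the simplicial model [KL21]. It is therefore consistent with univalence.*

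*Proof.* It suffices to construct the data in the generic context $\mathsf{Prop}_{\mathcal U'}$. All other instances are then obtained by precomposition with classifying maps, and so are strictly stable under substitution, as in [Wei22, Chapter 6].

The generic proposition is a Kan fibration whose fibers are empty or contractible. So the context is a disjoint union $\Gamma_0\sqcup\Gamma_1$, where the fibration is empty over $\Gamma_0$ and acyclic over $\Gamma_1$.

Let $X^\circ$ be the code of $\mathbf 0$ over $\Gamma_0$, and the code of $\mathbf 1$ over $\Gamma_1$. Let $\mathsf{down}$ be the unique map, and let $\mathsf{up}$ be given by a section over $\Gamma_1$. Then $\mathsf{down}\circ\mathsf{up}$ is an endomorphism of a subterminal object of the slice. Hence it is the identity. ∎

## 7 Conclusion and Outlook

### 7.1 Conclusion

Homotopy type theory with higher inductive types is consistent with the resizing axioms and inconsistent with the resizing rules. The obstruction is already present when the single contractible type $\sum_{X:\mathcal U}\mathsf{isContr}(X)$ is a judgmental retract of a small proposition.

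Structure that is unique up to homotopy therefore cannot always be made strict. In particular, it is unsafe to implement resizing by exempting a record of propositions, or a truncation, from universe checking while keeping its computation rules. Proposition 3.2 also excludes unrestricted recursion on contractible types, although such recursion inhabits no new type directly.

### 7.2 Outlook

The remaining case is annotated Martin-Löf type theory with univalence and the resizing rules, without recursive higher inductive types or coinductive types. If it is consistent, our results constrain any proof of that fact:

- it cannot go through a type-theoretic model topos (Theorem 6.1);
- it must make essential use of the annotations (Theorem 5.1);
- it cannot extend to propositional W-types (Theorem 4.5);
- it would show that $\lambda{\ast}$ has no fixed-point combinator (Proposition 5.2).

Conversely, constructing a tree type from the remaining type formers would prove this fragment inconsistent as well.
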